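\documentclass[reqno]{amsart}
\usepackage{a4wide, amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\norm[1]{\left\Vert #1 \right\Vert}

\begin{document}
\title[Limits of three-manifolds with scalar curvature bounds]{Limits of three-manifolds with scalar curvature and Sobolev bounds are topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of Riemannian three-manifolds, closed of unit volume or asymptotically flat, with bounds on the Sobolev constant and on the $L^{3/2}$ norm of the negative part of the scalar curvature. Neither bound is assumed small. The manifolds are orientable and have boundedly many prime summands, none of which is $S^2\times S^1$. With distance measured by the reciprocal of the Green function, a subsequence converges in the Gromov--Hausdorff sense, and we prove that the limit is a topological three-manifold. The convergence is realised by homeomorphisms, except that finitely many summands may shrink to points. For closed manifolds with a pointwise lower bound on scalar curvature, only spherical space forms can be lost. This is a counterpart for scalar curvature of the theorem of Simon and Topping on Ricci limit spaces.
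\end{abstract}

\maketitle

\section{Introduction}

A basic question about a lower curvature bound is how singular a limit of smooth manifolds satisfying it can be. In this paper, we address the topological side of this question for scalar curvature in dimension three. Our starting point is the work of Grant and Tassotti~\cite{GT} on the positive mass theorem for rough metrics. Their estimates are governed by two scale-invariant quantities, the Sobolev constant and the $L^{n/2}$ norm of the negative part of the scalar curvature, and they suggested spaces with a Sobolev inequality as a setting for a synthetic theory. We show that, for $n=3$ and under mild topological assumptions, bounds on these two quantities force limit spaces to be manifolds.

The model for our result is the following theorem of Simon~\cite{Si} and Simon--Topping~\cite{ST}.

\begin{theorem*}[Ricci limit spaces]
A pointed Gromov--Hausdorff limit of complete three-manifolds, with uniform lower bounds on the Ricci curvature and on the volume of the unit ball at the base point, is a topological three-manifold.
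\end{theorem*}

For scalar curvature, this statement is false. Lee, Naber and Neumayer~\cite{LNN} for $n\ge4$, and Kazaras and Xu~\cite{KX} for $n=3$, showed that a closed curve in a flat torus can be pulled to a point while the scalar curvature stays almost non-negative. The Riemannian distance must therefore be replaced. Let $(M,g)$ be a closed three-manifold of unit volume, with scalar curvature $s_g$. Let $G$ be the Green function of $1-\Delta$, normalised so that $G\sim1/\mathrm{dist}$ near the diagonal. We measure distance by
\[
b(x,y):=1/G(x,y).
\]
Under the classical bounds on Ricci curvature and diameter, $b$ is comparable to the Riemannian distance. Our non-collapsing hypothesis is a bound on the \emph{Sobolev constant\/} $c_1[g]$, the least constant such that
\begin{equation}\label{Sob}
\norm{\varphi}_{L^6}^2\le c_1[g]\,\norm{\nabla\varphi}_{L^2}^2
\end{equation}
for all $\varphi$ of mean zero. The simplest form of our result is as follows.

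\begin{theorem*}
Let $M$ be $S^3$, or a connected sum of closed, orientable, aspherical three-manifolds. Let $g_i$ be metrics of unit volume on $M$ with $s_{g_i}\ge-\Lambda$ and $c_1[g_i]\le\Lambda$. After passing to a subsequence and pulling back by diffeomorphisms, the functions $b_i$ converge uniformly on $M\times M$ to a function that vanishes only on the diagonal.
\end{theorem*}

For example, this applies to any sequence of Yamabe metrics on $S^3$ whose Yamabe constants have a positive lower bound, with no further hypothesis on curvature. We also obtain a more general statement, in which only an integral bound is required and the manifold may vary.

\begin{theorem*}
Let $(M_i,g_i)$ be closed, orientable three-manifolds of unit volume, without non-separating spheres and with boundedly many prime summands. Suppose that $c_1[g_i]\le\Lambda$ and $\norm{(s_{g_i})_-}_{L^{3/2}}\le\Lambda$. Then a subsequence of $(M_i,b_i)$ converges in the Gromov--Hausdorff sense to a closed topological three-manifold $X$. For large $i$, $M_i$ is the connected sum of $X$ with summands that shrink to finitely many points.
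\end{theorem*}

There is a corresponding result for asymptotically flat manifolds, which needs no bound on the mass and no uniformity in the asymptotics. In particular, limits of asymptotically flat metrics on $\R^3$ with these two bounds are homeomorphic to $\R^3$.

\smallskip
Our proof does not use Ricci flow. It begins with Stern's inequality~\cite{St} for the level sets of the Green function, as in~\cite{MW,AMO}. We deduce that $b$ is a quasi-metric, and that a definite proportion of its level sets are spheres. This gives uniform local contractibility, which is not enough to make the limit a manifold. Limits of uniformly locally contractible manifolds, studied in~\cite{GPW}, include non-manifolds such as Bing's dogbone space~\cite{Bi1,FO}, and Ahlfors regularity does not repair the defect~\cite{Se}. We use two further properties of the level sets. First, harmonicity prevents a typical level sphere from developing thin necks or folds, so that it converges to an \emph{embedded\/} sphere. Secondly, an $L^3$ gradient estimate bounds the number of triple intersections, which leads to fine triangulations of bounded complexity. A shrinking argument in the style of Bing then applies.

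\smallskip
The closest earlier result is that of Lee, Naber and Neumayer~\cite{LNN}. They obtain manifold limits in all dimensions, for their $d_p$ distance, when the entropy is almost Euclidean. The point of our theorem is that no closeness to a model is assumed. The stability theorems of~\cite{DS,ABK} also concern sequences near a rigid model, while~\cite{LLS,MY1,MY2} treat rough metrics, or rough convergence, on a manifold given in advance. The general compactness problem is surveyed in~\cite{So}. Spherical level sets of Green functions were used to study a single open manifold by Carron~\cite{Ca}, under the same two analytic hypotheses as ours; see also~\cite{YZ}. The use of $1/G$ as a distance comes from the theory of Ricci curvature~\cite{Co,BS}, and our notion of convergence is close to the spectral convergence of~\cite{KK}. The idea of shrinking inside small spheres is taken from Woodruff~\cite{Wo}; compare also~\cite{DR}.

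\smallskip
In Section~\ref{sec:class}, we define our classes of metrics and state the main theorem. Section~\ref{sec:elliptic} contains the estimates for the Green function, and Section~\ref{sec:spheres} studies its level spheres. We construct the triangulations in Section~\ref{sec:tri} and complete the proof in Section~\ref{sec:shrink}. The last section comments on mass and on what remains open.

\section{Sobolev bounds and the manifold theorem}
\label{sec:class}

\noindent\textbf{Topological assumption}: Our manifolds are smooth, connected, orientable and three-dimensional, and every embedded two-sphere in them separates.

\medskip
Fix $\Lambda\ge1$. Let $\cC(\Lambda)$ be the class of closed $(M,g)$ of unit volume such that
\begin{equation}\label{bounds}
c_1[g]\le\Lambda,\qquad \norm{(s_g)_-}_{L^{3/2}}\le\Lambda.
\end{equation}
In this case $G_x=G(x,\cdot)$ solves $(1-\Delta)G_x=4\pi\delta_x$.

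We call $(M,g)$ \emph{asymptotically flat\/} if the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^3$, where $\partial^k(g_{ij}-\delta_{ij})=O(|x|^{-q-k})$ for $k\le2$ and some $q>\frac12$. Let $\cA(\Lambda)$ be the class of such manifolds satisfying~\eqref{bounds}, where $c_1[g]$ is now the best constant in~\eqref{Sob} for compactly supported $\varphi$. In this case $G_x$ is the solution of $-\Delta G_x=4\pi\delta_x$ that decays at infinity. The class $\cA(\Lambda)$ is invariant under scaling.

In both cases we put $b=1/G$, $b(x,x)=0$, $b_x=b(x,\cdot)$ and $B(x,r)=\{b_x<r\}$, and we write $\mu$ for the Riemannian measure. The letters $c,C$ denote positive constants that depend only on $\Lambda$.

\begin{proposition}\label{prop:apriori}
There are $A\ge2$ and $\alpha\in(0,1)$, depending only on $\Lambda$, such that in either class
\begin{gather}
b(x,z)\le A\max\{b(x,y),b(y,z)\},\label{quasi}\\
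cr^3\le\mu(B(x,r))\le Cr^3,\label{Ahlfors}\\
|b(x,y)^\alpha-b(z,y)^\alpha|\le C\,b(x,z)^\alpha.\label{Holder}
\end{gather}
In the closed case, $b\le C$ and \eqref{Ahlfors} is asserted for $r\le1$.
\end{proposition}

This is proved in Section~\ref{sec:elliptic}. It follows that
\[
d(x,z):=\sup_y|b(x,y)^\alpha-b(z,y)^\alpha|
\]
is a metric with $b^\alpha\le d\le Cb^\alpha$, for which $b^\alpha$ is $1$-Lipschitz in each variable.

\begin{definition}
We say that $(M_i,g_i)$ \emph{converges to $(X,b,\mu)$} if $(M_i,d_i,\mu_i)$ converges to $(X,d,\mu)$ in the measured Gromov--Hausdorff sense and $b_i\to b$ locally uniformly. In the asymptotically flat case, the convergence is pointed, with arbitrary base points $o_i$.
\end{definition}

By Gromov's compactness theorem and the Arzel\`a--Ascoli theorem, every sequence in either class has a convergent subsequence. The limit satisfies \eqref{quasi}--\eqref{Holder}.

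To treat the two cases together, we write $\overline M=M$ and $\overline X=X$ in the closed case. Otherwise $\overline M$ and $\overline X$ are the one-point compactifications, with the metric
\[
\min\Big\{d(x,y),\ \frac1{1+d(o,x)}+\frac1{1+d(o,y)}\Big\}.
\]
Thus $\overline M$ is always a closed manifold, and $\overline M_i\to\overline X$.

\begin{theorem}\label{thm}
Let $(M_i,g_i)$ be a sequence in $\cC(\Lambda)$, or in $\cA(\Lambda)$, converging to $(X,b,\mu)$. Suppose that the number of prime summands of $\overline M_i$ is bounded. Then $\overline X$ is a closed topological three-manifold. Moreover, the following hold along a subsequence.
\begin{enumerate}
\item There are a finite set $Y\subset\overline X$ and, for $y\in Y$, compact domains $P_{y,i}\subset\overline M_i$ that converge to $y$. Each is bounded by a sphere and is not a ball. If $N_i$ is obtained from $\overline M_i$ by replacing these domains by balls, then there are homeomorphisms $\overline X\to N_i$ that converge uniformly to the identity. Here the inserted balls are regarded as converging to the points $y$.
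\item In the closed case, if $s_{g_i}\ge-\Lambda$, then every prime summand of $P_{y,i}$ is a spherical space form.
\end{enumerate}
\end{theorem}

We shall first show that the $N_i$ are homeomorphic to one another by maps that move points very little. This produces a complete metric space $\cF$ of maps from a fixed manifold onto $\overline X$. We then use Baire's theorem twice: a generic element of $\cF$ is injective over many embedded spheres, and it is then injective everywhere.

\begin{remark}
In the first of our theorems in the introduction, $Y$ is empty, by~(2) and the uniqueness of prime decompositions. That theorem follows because homeomorphisms of three-manifolds can be uniformly approximated by diffeomorphisms~\cite{Mu}.
\end{remark}

\begin{remark}
A Yamabe metric of unit volume with Yamabe constant $\mathcal Y>0$ satisfies $\mathcal Y\norm{\varphi}_6^2\le8\norm{\nabla\varphi}_2^2+\mathcal Y\norm{\varphi}_2^2$. The second variation at $\varphi=1$ gives $\lambda_1\ge\mathcal Y/2$. Hence $c_1[g]\le10/\mathcal Y$.
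\end{remark}

\section{Elliptic estimates and conformal transformations}
\label{sec:elliptic}

Until Section~\ref{sec:conformal}, $(M,g)$ lies in $\cA(\Lambda)$. We write $v=v_x=\log G_x$.

\begin{lemma}\label{lem:conn}
For $s>0$, the sets $\{G_x>s\}$ (which includes $x$) and $\{G_x<s\}$ are connected. A regular level set is either a single sphere or has non-positive Euler characteristic.
\end{lemma}
\begin{proof}
By the maximum principle, each component of the first set contains $x$, and each component of the second is unbounded. There is only one end, so both sets are connected. Consequently, if a regular level set has several components, none of them separates $M$, and so none is a sphere.
\end{proof}

\begin{lemma}\label{lem:slab}
Let $e_x=|\nabla v|^3+|\nabla^2v|^2/|\nabla v|$, with $e_x=0$ at critical points. For every $t\in\R$,
\begin{equation}\label{slab}
c\le\int_{\{t<v<t+1\}}|\nabla v|^3\le\int_{\{t<v<t+1\}}e_x\le C.
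\end{equation}
The bounds~\eqref{Ahlfors} hold, and $\int_{B(x,r)}|\nabla b_x|^3\le Cr^3$. Finally, there is $L_0(\Lambda)$ such that, in any interval of length $L\ge L_0$, the regular values $t$ for which $\{v=t\}$ is a sphere have measure at least $cL$.
\end{lemma}
\begin{proof}
Write $G=G_x$, $\nu=\nabla G/|\nabla G|$ and $w(s)=\int_{\{G=s\}}|\nabla G|^2$. The divergence theorem gives $w'(s)=\int_{\{G=s\}}\nabla^2G(\nu,\nu)$. Stern's inequality~\cite[\S2]{St}, with a weight depending on $G$, states that
\[
w''(s)\ge\frac12\int_{\{G=s\}}\Big(\frac{|\nabla^2G|^2}{|\nabla G|^2}+s_g\Big)-2\pi\chi(\{G=s\})
\]
in the sense of distributions. Put $D=\nabla^2v-2\,dv\otimes dv+|\nabla v|^2g$. Then $GD=\nabla^2G-G^{-1}|\nabla G|^2(3\nu\otimes\nu-g)$, so that
\[
\frac{|\nabla^2G|^2}{2|\nabla G|^2}=\frac{|D|^2}{2|\nabla v|^2}+\frac{3\nabla^2G(\nu,\nu)}{G}-\frac{3|\nabla G|^2}{G^2}.
\]
The function $a(t)=e^{-2t}w(e^t)=\int_{\{v=t\}}|\nabla v|^2$ satisfies $a''-a=w''-3w'/s+3w/s^2$, where $s=e^t$. Hence
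\begin{equation}\label{ODE}
a-a''+\frac12\int_{\{v=t\}}\frac{|D|^2}{|\nabla v|^2}\le2\pi\chi(\{v=t\})+\frac12\int_{\{v=t\}}(s_g)_-.
\end{equation}
The standard asymptotics of $G$ at the pole and at infinity show that $a$ is bounded. We may therefore test~\eqref{ODE} against $\psi(t)=1/\cosh(\frac12(t-t_0))$, for which $\psi''\le\psi/4$. Set $J=\int_M\psi(v)|\nabla v|^3$. The coarea formula, H\"older's inequality and $\chi\le2$ give
\[
\frac34J+\frac12\int_M\psi(v)\frac{|D|^2}{|\nabla v|}\le C+\frac12\Lambda J^{1/3}.
\]
This proves the upper bound in~\eqref{slab}. Summing over slabs gives the bound on $\nabla b_x$.

The function $\min\{G,1/r\}$ has Dirichlet energy $4\pi/r$, so the Sobolev inequality yields $\mu(B(x,r))\le(4\pi\Lambda r)^3$. On the slab $S=\{t<v<t+1\}$, we have
\[
4\pi(1-e^{-1})e^{-t}=\int_S|\nabla v|^2\le\Big(\int_S|\nabla v|^3\Big)^{2/3}\mu(S)^{1/3}.
\]
Together with the two upper bounds, this gives the lower bounds in~\eqref{slab} and~\eqref{Ahlfors}.

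Finally, let $T$ be the set of spherical levels in an interval of length $L$. Test~\eqref{ODE} against a cut-off function of the interval that equals $1$ at distance at least $1$ from its ends. By~\eqref{slab} and Lemma~\ref{lem:conn}, we get $cL-C\le4\pi|T|+CL^{1/3}$.
\end{proof}

\begin{proposition}
The inequality~\eqref{quasi} holds in $\cA(\Lambda)$.
\end{proposition}
\begin{proof}
By scaling, it suffices to bound $L\ge L_0$ under the assumptions $G(x,y)>1$, $G(z,y)>1$ and $G(x,z)<e^{-L}$. Consider the proper map $\Psi=(v_x,v_z)\colon M\setminus\{x,z\}\to\R^2$.

Let $t\in(-L,0)$ be a spherical level of $v_x$. The connected set $\{v_z>0\}$ contains $y$ and $z$, so it meets $\{v_x=t\}$. So does the connected set $\{v_z<-L\}$, which contains $x$ and a neighbourhood of infinity. Thus $v_z$ takes every value in $(-L,0)$ on this sphere. It follows that the image of $\Psi$ contains a set $Z\subset(-L,0)^2$ of area at least $cL^2$, over which $\nabla v_x\ne0$.

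Let $\mathsf m$ be the push-forward of $(e_x+e_z)\mu$ under $\Psi$. We claim that each point of $Z$ is the centre of a disc $D_\rho$, of radius $\rho\le1$, with $\mathsf m(D_\rho)>\eps\rho^2$, where $\eps=\eps(\Lambda)>0$. Suppose not. Put
\[
f=(|\nabla v_x|^2+|\nabla v_z|^2)^{1/4},\qquad V(\rho)=\int_{\Psi^{-1}(D_\rho)}f^6.
\]
Then $|\nabla f|^2\le e_x+e_z$ and $f^6\le2(e_x+e_z)$. Apply the Sobolev inequality to $f\,\zeta(\Psi)$, where $\zeta$ cuts off between $D_{\rho/2}$ and $D_\rho$. This gives
\[
V(\rho/2)^{1/3}\le C\big(\eps\rho^2+\rho^{-2}V(\rho)\big).
\]
If $\eps$ is small, induction gives $V(\rho)\le2\eps\rho^4$ for $\rho=1,\frac12,\frac14,\dots$. However, $\Psi^{-1}(D_\rho)$ contains a geodesic ball, of radius proportional to $\rho$, about a point where $f>0$. Hence $\liminf_{\rho\to0}\rho^{-3}V(\rho)>0$, a contradiction.

The Vitali covering lemma and~\eqref{slab} now give $cL^2\le C\,\mathsf m([-L-1,1]^2)\le C(L+2)$.
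\end{proof}

We enlarge $A$ so that $A\ge e^{L_0}$. Then every interval $(r,Ar)$ contains a set of radii $r'$, of positive measure, for which $\partial B(x,r')$ is a smooth sphere.

\begin{lemma}
If $b(x,z)\le c\,b(x,y)$, then
\begin{equation}\label{logHolder}
|\log G(y,z)-\log G(y,x)|\le C\big(b(x,z)/b(x,y)\big)^\alpha.
\end{equation}
Consequently~\eqref{Holder} holds in $\cA(\Lambda)$.
\end{lemma}
\begin{proof}
Let $h>0$ be harmonic on $\Omega=B(x,2A^2R)$. By balayage, on $B(x,R)$ we have $h=\int G^\Omega(\cdot,p)\,d\sigma(p)$. Here $G^\Omega$ is the Dirichlet Green function and $\sigma\ge0$ is supported in $\{b_x=R\}$. For $p$ in this set, \eqref{quasi} gives $G_p\le1/(2AR)$ on $\partial\Omega$, and $1/(AR)\le G_p\le A/R$ on $B(x,R/A)$. Hence $1/(2AR)\le G^\Omega(\cdot,p)\le A/R$ on $B(x,R/A)$, and so $\sup h\le2A^2\inf h$ on that ball.

As usual, iterating this Harnack inequality gives
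\[
\operatorname{osc}_{B(x,r)}h\le C(r/R)^\alpha\operatorname{osc}_{B(x,R)}h
\]
for every harmonic $h$. Apply this to $G_y$ on $B(x,b(x,y)/A)$, where it is comparable to $G(x,y)$, to obtain~\eqref{logHolder}. This implies~\eqref{Holder} when $b(x,z)\le c\,b(x,y)$. In the remaining case, \eqref{Holder} follows from~\eqref{quasi}.
\end{proof}

\subsection{Estimates for closed manifolds}\label{sec:conformal}

Let $(M,g)\in\cC(\Lambda)$ and $o\in M$. The metric $\hat g=G_o^4g$ on $M\setminus\{o\}$ is asymptotically flat, with $q=1$, in inverted normal coordinates. We have $s_{\hat g}=G_o^{-4}(s_g-8)$ and
\[
\int|\nabla\varphi|_{\hat g}^2\,d\hat\mu=\int\big(|\nabla(G_o\varphi)|^2+(G_o\varphi)^2\big)\,d\mu
\]
for compactly supported $\varphi$. Hence $\hat g\in\cA(2\Lambda+8)$. Its Green function is
\begin{equation}\label{Kelvin}
\hat G(x,z)=\frac{G(x,z)}{G_o(x)G_o(z)}.
\end{equation}

\begin{proof}[Completion of the proof of Proposition~\ref{prop:apriori}]
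Testing the equation for $G_x$ against $\min\{G_x,1/r\}$ gives $\mu(B(x,r))\le Cr^3$, and so $\norm{G_x}_2\le C$. Since $\int G_x=4\pi$, we have $G_x\ge2\pi$ on a set of volume at least $c$. Testing against $1/G_x$ gives $\norm{\nabla\log G_x}_2=1$. By~\eqref{Sob}, it follows that $G_x\ge c$ on a set of volume at least $3/4$.

By~\eqref{Kelvin}, the inequality~\eqref{quasi} for $\hat g$ implies
\[
G(x,z)\,G_y(o)\ge c\,\min\{G(x,y),G(y,z)\}\,\min\{G_x(o),G_z(o)\}.
\]
Integrating over $o$ proves~\eqref{quasi} for $g$. Choosing $y$ with $G_x(y),G_z(y)\ge c$ then shows that $G\ge c$ everywhere.

Given $x$, the upper volume bound allows us to choose $o$ with $b(x,o)\ge c$. Then $c\le G_o\le C$ on a ball $B(x,r_0)$, where $r_0=r_0(\Lambda)$. On this ball, $\hat b$ and $\hat\mu$ are comparable to $b$ and $\mu$. Moreover, $\hat b\ge c\,b$ everywhere. This gives~\eqref{Ahlfors}.

Finally, $\psi=1/G_o$ is bounded and, by~\eqref{Kelvin}, satisfies
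\[
4\pi\psi=\int\hat G(\cdot,y)\,\psi(y)^5\,d\hat\mu(y),\qquad\int\psi^5\,d\hat\mu=4\pi.
\]
Let $\rho=\hat b(x,z)$ be small. The region $\{\hat b_x\le C\rho\}$ contributes at most $C\rho^2$ to $|\psi(x)-\psi(z)|$. By~\eqref{logHolder} and~\eqref{Ahlfors} for $\hat g$, its complement contributes at most $C\rho^\alpha\int\hat b_x^{-1-\alpha}\psi^5\,d\hat\mu\le C\rho^\alpha$. Thus~\eqref{Kelvin} transfers~\eqref{logHolder}, and hence~\eqref{Holder}, to $g$.
\end{proof}

\section{Level spheres}
\label{sec:spheres}

A limit of embedded spheres can be very wild. We now show that most level spheres satisfy conditions which exclude this.

\begin{definition}
A family of two-spheres, each in a metric space, is \emph{uniformly regular\/} if for every $\eps>0$ there is $\delta>0$ such that, on each sphere of the family:
\begin{itemize}
\item[(R1)] points at distance less than $\delta$ are joined by an arc of diameter at most $\eps$;
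\item[(R2)] simple closed curves of diameter less than $\delta$ bound discs of diameter at most $\eps$.
\end{itemize}
\end{definition}

It makes no difference here whether we use $d$ or $b$.

\begin{proposition}\label{prop:regular}
For each $(M,g)\in\cA(\Lambda)$ and $x\in M$, one can choose a set of regular values of $b_x$ in $(1,A)$, of measure at least $c$, whose level sets are spheres. The choice can be made so that the family of all these spheres, as $M$ and $x$ vary, is uniformly regular.
\end{proposition}
\begin{proof}
We work with the values $t\in(1/A,1)$ of $G=G_x$, and measure diameters by $b$. Fix $\eps\le1$. We show that (R1) and (R2) hold for this $\eps$, with a uniform $\delta$, outside a set of levels of arbitrarily small measure. Applying this to $\eps=2^{-k}$, with summable losses, proves the proposition by Lemma~\ref{lem:slab}.

Put $\rho=A^{-11}\eps$, and cover $\{1\le b_x\le A\}$ by boundedly many balls $B(z,\rho/A)$ centred in this set. For each $z$, choose $\Omega_z=B(z,R)$ with $A^6\rho\le R\le A^7\rho$, such that $\partial\Omega_z$ is a sphere. On $\Omega_z$, the function $G$ is harmonic and at most $A$. Given $\sigma,\tau>0$, discard $t$ if one of the following holds for some $z$:
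\begin{itemize}
\item[(a)] a component of $\Omega_z\cap\{G>t\}$ that meets $B(z,\rho)$ has volume at most $\sigma$;
\item[(b)] two components of $\Omega_z\cap\{G>t\}$, each of volume greater than $\sigma$, lie in the same component of $\Omega_z\cap\{G>t-\tau\}$;
\item[(c)] $\mu(\Omega_z\cap\{|G-t|\le\tau\})>\sigma$.
\end{itemize}
Discard also the levels at which (a) or (b) holds with $(-G,-t)$ in place of $(G,t)$, and the null set of levels that are not transverse to some $\partial\Omega_z$.

\smallskip
\emph{Step 1: few levels are discarded.} A non-negative subharmonic function $w$ satisfies the mean value inequality
\[
w(y)\le\frac3{4\pi r^3}\int_{B(y,r)}w\,|\nabla b_y|^2\le\frac Cr\,\mu(\{w>0\})^{1/3}\sup_{B(y,r)}w.
\]
The first inequality is Green's formula, and the second uses Lemma~\ref{lem:slab}. Let $U$ be a component of $\Omega_z\cap\{G>t\}$ that meets $B(z,\rho)$. Then $w=(G-t)\mathbf 1_U$ is subharmonic on $\Omega_z$. We apply the inequality six times, on the balls $B(z,A^j\rho)$. It shows that the interval
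\[
I_U=\big[\,t,\ \sup\nolimits_{U\cap B(z,\rho)}G\big)
\]
has length at most $C_\eps\,\mu(U)^2$. Two such components, at any two levels, are disjoint or nested, and in the second case so are their intervals. A finite union of intervals $I_U$ with $\mu(U)\le\sigma$ is therefore covered by the intervals of disjoint components. Its measure is at most $C_\eps\,\sigma\mu(\Omega_z)$. An arbitrary union of such half-open intervals is the union of countably many of them. Thus (a) discards measure at most $C_\eps\sigma$.

Suppose that (b) holds at levels $t_1<\dots<t_k$ whose gaps exceed $\tau$. The components of volume greater than $\sigma$ at the levels $t_j-\tau$ and $t_j$ form a forest under inclusion. It has at least $k$ branching vertices, and hence more than $k$ leaves. The leaves are disjoint sets, so $k\sigma\le\mu(\Omega_z)$. Thus (b) discards measure at most $C_\eps\tau/\sigma$. By Fubini's theorem, so does~(c). We choose first $\sigma$ and then $\tau$ to be small.

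\smallskip
\emph{Step 2: the remaining spheres are regular.} Let $\Sigma=\{G=t\}$ be one of them. By~\eqref{Holder}, there is a uniform $\delta\le\rho/A$ such that $|G-t|<\tau$ on $\{b_p\le A\delta\}$ for all $p\in\Sigma$.

Let $p,q\in\Sigma$ with $b(p,q)<\delta$, and choose $z$ with $p\in B(z,\rho/A)$. The ball $B(p,\delta)$ is connected and lies in $B(z,\rho)$. Since (a) and (b) fail, it meets only one component of $\Omega_z\cap\{G>t\}$, and only one of $\Omega_z\cap\{G<t\}$. So there is a loop in $\Omega_z$ that crosses $\Sigma$ exactly at $p$ and $q$. The component of $\Sigma\cap\overline\Omega_z$ through $p$ is a planar surface. We can close it up to an embedded sphere by disjoint discs just outside the sphere $\partial\Omega_z$. The resulting sphere separates, so the loop crosses it an even number of times. Hence $q$ lies in the same component, which proves~(R1).

Now let $\gamma\subset\Sigma\cap B(p,\delta)$ be a simple closed curve through $p$, and suppose that both discs that it bounds have diameter greater than $\eps$. They contain points $q_1$ and $q_2$ with $b(p,q_j)>\eps/A$. Choose $O=B(p,\delta')$, with $\delta\le\delta'\le A\delta$, whose boundary is a sphere transverse to $\Sigma$. If $q_j\in B(z,\rho/A)$, then $\Omega_z$ misses $\overline O$. Since (a) and (c) fail, $q_j$ can be joined to $\{G>t+\tau\}$ within $\Omega_z\cap\{G>t\}$. The set $\{G>t+\tau\}$ is connected and misses $\overline O$. The same holds on the other side of $\Sigma$. We obtain a loop that misses $\overline O$ and crosses $\Sigma$ exactly at $q_1$ and $q_2$. The component of $\Sigma\setminus O$ through $q_1$ does not contain $q_2$. Closing it up by discs inside $O$ gives a non-separating sphere. This contradiction proves~(R2).
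\end{proof}

The next statement collects the analytic information needed for part~(1) of Theorem~\ref{thm}.

\begin{corollary}\label{cor:cutoff}
There is an integer $n=n(\Lambda)$ with the following property. For every $r>0$ and every $M$ in either class, there are smooth functions $u_1,\dots,u_m\colon\overline M\to[0,1]$ such that, with bounds depending only on $\Lambda$ and $r$:
\begin{itemize}
\item[(S1)] $m$ and $\norm{\nabla u_j}_{L^3}$ are bounded, and the $u_j$ are equicontinuous;
\item[(S2)] $\overline M$ is covered by connected sets $Q_j$ on which $u_j=1$;
\item[(S3)] the supports have diameter at most $r$, and fall into $n$ families of pairwise disjoint sets;
\item[(S4)] there are sets $T_j\subset(\frac13,\frac23)$ of regular values of $u_j$, of measure bounded below, whose level sets are uniformly regular spheres.
\end{itemize}
\end{corollary}
\begin{proof}
Fix a smooth non-increasing $\zeta$ that equals $1$ on $[0,1]$, vanishes on $[3A,\infty)$, and maps $[2,2A]$ diffeomorphically onto $[\frac13,\frac23]$. In the closed case, take the functions $\zeta(\hat b_x/\rho)$. Here $\rho$ is small, $x$ runs through a maximal $c\rho$-separated set for $b$, and $\hat g$ is chosen for each $x$ as in Section~\ref{sec:conformal}. Note that $\norm{\nabla u}_{L^3}$ is conformally invariant. In the asymptotically flat case, take $1-\zeta(b_o/R)$ for a large $R$, together with the functions $\zeta(b_x/\rho)$ for such a net in $B(o,4AR)$. The bound on $n$ follows from~\eqref{quasi} and~\eqref{Ahlfors}. The other properties follow from Lemmas~\ref{lem:conn} and~\ref{lem:slab}, the estimate~\eqref{Holder}, and Proposition~\ref{prop:regular} after scaling.
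\end{proof}

\section{Triangulations of bounded complexity}
\label{sec:tri}

From now on, we work with the sequence of Theorem~\ref{thm}, and write $M_i$ and $X$ for $\overline M_i$ and $\overline X$. We embed these spaces isometrically in a Banach space $E$, so that $M_i\to X$ in the Hausdorff sense. We use Corollary~\ref{cor:cutoff} for $r=1,\frac12,\frac13,\dots$. By a diagonal argument we may assume that, for each such $r$, the number $m$ and the division into families are eventually independent of $i$, and that each $u_j$ converges to a continuous function on $X$. We usually suppress the index $i$.

\subsection{Removing small summands}
Consider all choices of a subsequence, a finite set $Y\subset X$, and domains $P_{y,i}$ converging to $y\in Y$, each bounded by a sphere and not a ball. We may take the total number of prime summands in these domains to be constant along the subsequence. By the Kneser--Milnor theorem this number is bounded, and we fix a choice that maximises it.

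Let $N_i$ be the manifold obtained by replacing the $P_{y,i}$ by balls. Let $f_i\colon N_i\to E$ be the inclusion away from these balls, extended over each ball into the convex hull of its boundary values. We extend the $u_j$ in the same way. We add to $Q_j$ each inserted ball whose domain it meets, so that $u_j\ge1-o(1)$ on $Q_j$. We remove from $T_j$ the values taken on the $P_{y,i}$, whose measure tends to zero. The \emph{size\/} of a subset of $N_i$ is the diameter of its image under $f_i$.

\begin{lemma}\label{lem:balls}
If $r$ is small and $i$ is large, then $\{u_j\ge t\}\subset N_i$ is a three-ball for all $t\in T_j$. Consequently, for each $\eps>0$ there is $\delta>0$ such that, for large $i$, every subset of $N_i$ of size less than $\delta$ lies in the interior of a three-ball of size less than $\eps$.
\end{lemma}
\begin{proof}
By (S1) and (S2), a sufficiently small set lies in $\{u_j>\frac23\}$ for some $j$. So the first assertion implies the second. For the same reason, subsets of $M_i$ that converge to a point can be enclosed in domains, bounded by spheres, that converge to this point.

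Suppose that the first assertion fails. Along a subsequence we then find domains $K_i\subset M_i$ that converge to a point $x$, are bounded by spheres missing the $P_{y,i}$, and do not become balls in $N_i$. If $x\notin Y$, we add $K_i$ to our collection. If $x\in Y$, we replace $P_{x,i}$ by a domain enclosing $K_i\cup P_{x,i}$. Either step increases the number of prime summands, contrary to our choice.
\end{proof}

In particular, by Alexander's theorem, a smooth sphere of small size bounds a ball of small size.

\subsection{Construction of the triangulations}

\begin{proposition}\label{prop:tri}
For each $\eps>0$ and all large $i$, the manifold $N_i$ has a triangulation whose simplices have size less than $\eps$, and whose number of simplices is bounded independently of $i$.
\end{proposition}
\begin{proof}
Fix a small $r$. In this proof, ``bounded'' means bounded independently of $i$. Choose $\eta>0$ so that, for large $i$, each $u_j$ varies by less than $\frac1{10}$ on sets of size $4^{m+1}\eta$. Let $\delta$ correspond to $\eta$ in~(R2).

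\smallskip
\emph{Step 1: choice of spheres.} By the area formula and H\"older's inequality,
\[
\int_{\R^3}\#(u_j,u_k,u_l)^{-1}(t)\,dt\le\norm{\nabla u_j}_3\norm{\nabla u_k}_3\norm{\nabla u_l}_3,
\]
where we count points in $M_i$. The same estimate holds with $u_l$ replaced by one of the functions $u'_l$ that Corollary~\ref{cor:cutoff} provides at a scale less than $\delta$. On any circle of size at least $\delta$, some $u'_l$ takes every value in $[0,1]$. By Chebyshev's inequality and Sard's theorem, we can therefore choose $t_j\in T_j$ such that the spheres $\Sigma_j=\{u_j=t_j\}$ are in general position, with boundedly many triple points and boundedly many double circles of size at least $\delta$.

Call a double circle \emph{minor\/} if it has size less than $\delta$ and contains no triple point. All but boundedly many double circles are minor. Each minor circle bounds a disc of size at most $\eta$ in each of its two spheres.

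\smallskip
\emph{Step 2: removal of the minor circles.} We modify the surfaces in $m$ rounds. Throughout, each $\Sigma_j$ remains a disjoint union of spheres, and ``minor'' refers only to surviving circles from Step~1. At the start of round $j$, each minor circle will bound a disc of size at most $4^j\eta$ in each of its two surfaces.

In round $j$, we keep $\Sigma_j$ fixed. The other surfaces trace a graph on it. Let $D\subset\Sigma_j$ be the disc of a minor circle. Choose a connected component $\Gamma\subset D$ of the graph that is innermost, in the sense that the subdiscs of $D$ bounded by its circles meet no other component. Compress the other surfaces along these subdiscs, taking for each surface its innermost circles first. Each compression is made in a very thin neighbourhood of its disc. This removes $\Gamma$ from $\Sigma_j$.

If $\Gamma$ is a single circle, no other intersection changes. Otherwise $\Gamma$ contains triple points. The compressions then leave the minor circles untouched, and create a number of triple points and double circles that is bounded in terms of the number of vertices of $\Gamma$. We repeat until $\Sigma_j$ carries no minor circle. The second case occurs boundedly often, so the numbers of triple points and of non-minor circles remain bounded. During the round, a disc in another surface changes only by having subdiscs replaced by caps, of size at most slightly more than $4^j\eta$. This gives the size bound for the next round.

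After $m$ rounds there are boundedly many double circles and triple points. All changes to $\Sigma_j$ have taken place in $\{\frac15<u_j<\frac45\}$. Surfaces in the same family are therefore still disjoint, and a path from $Q_j$ to a distant point still crosses $\Sigma_j$ an odd number of times. Since $Q_j$ is connected, some component of $\Sigma_j$ bounds a small ball $K_j\supset Q_j$. We keep only this component.

\smallskip
\emph{Step 3: a decomposition into balls.} The union of the spheres is now, as an abstract polyhedron, triangulated by boundedly many simplices. Its complementary regions may still be knotted. We therefore construct, one family at a time, a collection of small piecewise smooth three-balls with disjoint interiors, called \emph{cells}, that covers the $K_j$ of the families used so far. We begin with no cells.

Let $\Sigma$ be the union of the spheres of the next family. For each existing cell $K$, replace $\Sigma\cap K$ by disjoint properly embedded discs with the same boundary, obtained by pushing discs of $\partial K$ slightly inwards. The result is again a disjoint union of small spheres. The small balls that they bound are nested or disjoint, and we declare the maximal ones to be cells. The old cells are cut by the discs into balls. We retain as cells those pieces that are not contained in the new cells.

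The region covered by the cells has not decreased. It also contains each $K_j$ of the present family. Indeed, modulo $2$, the surface $\Sigma_j$ has changed by the boundary of a chain lying in the old cells that it meets. The sum of this chain, of $K_j$, and of the balls bounded by the components of the modified $\Sigma_j$ is a three-cycle of small support. It therefore vanishes, which proves the assertion.

There are boundedly many new discs. They meet the unused spheres in parallel copies of the traces of those spheres on the boundaries of the cells. Hence the boundaries of the cells, together with the unused spheres, still form a polyhedron with boundedly many simplices.

If the old cells have size at most $s$, then the new spheres have size at most $2r+2s$. There are only $n$ families, and $n$ does not depend on $r$. By Lemma~\ref{lem:balls}, all cells therefore have size less than $\eps$ if $r$ is small enough. At the end, the cells cover $N_i$. We triangulate each of them as the cone over its boundary.
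\end{proof}

\begin{corollary}\label{cor:resolution}
Along a subsequence, there are a closed three-manifold $N$ and homeomorphisms $h_i\colon N\to N_i$ such that $f_i\circ h_i$ converges uniformly.
\end{corollary}
\begin{proof}
Take $\eps=2^{-k}$. Along a subsequence, the triangulations are isomorphic and the images of corresponding vertices converge. For large $i,i'$ in it, we obtain homeomorphisms $h\colon N_i\to N_{i'}$ with $\norm{f_{i'}\circ h-f_i}_\infty\le3\cdot2^{-k}$. Pass to a diagonal subsequence and compose these maps.
\end{proof}

\section{The shrinking argument}
\label{sec:shrink}

Fix a metric on $N$. Let $\cF$ be the set of continuous maps $f\colon N\to X$ such that
\[
\inf_h\norm{f_i\circ h-f}_\infty\to0\quad\text{as }i\to\infty,
\]
where $h$ runs over the homeomorphisms $N\to N_i$. By Corollary~\ref{cor:resolution}, $\cF$ is non-empty. It is complete in the uniform metric, it consists of surjections, and it is invariant under composition with homeomorphisms of $N$. Part~(1) of Theorem~\ref{thm} amounts to the existence of an injective element of $\cF$. By Lemma~\ref{lem:balls}, each $f\in\cF$ has the following property.
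\begin{itemize}
\item[(B)] For each $\eps>0$ there is $\delta>0$ such that any subset of $N$ whose image has diameter less than $\delta$ lies in a three-ball whose image has diameter less than $\eps$.
\end{itemize}

We require four classical results.
\begin{itemize}
\item[(T1)] If uniformly regular spheres in a compact metric space converge, in the Hausdorff sense, to a set with more than one point, then this set is a sphere~\cite{Wh}. (Such convergence is $1$-regular in Whyburn's terminology.) Moreover, the spheres have parametrisations that converge uniformly to a parametrisation of the limit~\cite{HD}.
\item[(T2)] For each $\eps>0$ there is $\delta>0$ with the following property. If $F\colon S^3\to S^3$ is a homotopy equivalence whose homotopies have tracks of diameter less than $\delta$, measured in the round target, then $F$ is $\eps$-close to a homeomorphism~\cite{Ja}.
\item[(T3)] Let $K$ be a compact subset of an open set $U\subset S^3$. An embedding of $U$ sufficiently close to the inclusion agrees on $K$ with a homeomorphism of $S^3$ that is as close as we please to the identity~\cite{EK}.
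\item[(T4)] A sphere in $\R^3$ that can be uniformly approximated by embeddings into each of its complementary domains is tame~\cite{Bi2}. In particular, it bounds a closed three-ball.
\end{itemize}

Let $u\colon X\to[0,1]$ be the limit of one of the functions $u_j$, at a small scale $r$. Suppose that $\sigma\colon S^2\to X$ is an embedding with image $\{u=t\}$, and let $f\in\cF$. An \emph{$\eta$-lift\/} of $\sigma$ is a locally flat embedding $\lambda\colon S^2\to N$, with $\norm{f\circ\lambda-\sigma}_\infty<\eta$, that bounds a three-ball $K$ such that
\[
\{u\circ f\ge t+\eta\}\subset\operatorname{int}K,\qquad K\subset\{u\circ f>t-\eta\}.
\]

\begin{lemma}\label{lem:limitspheres}
There are a non-empty set $T\subset(\frac13,\frac23)$ and embeddings $\sigma_t\colon S^2\to X$, for $t\in T$, with image $\{u=t\}$, such that:
\begin{enumerate}
\item $\sigma_t$ has an $\eta$-lift for every $f\in\cF$ and $\eta>0$;
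\item for each $t\in T$, there are sequences $t_k\in T$ tending to $t$, one strictly from above and one strictly from below, along which $\sigma_{t_k}\to\sigma_t$ uniformly.
\end{enumerate}
\end{lemma}
\begin{proof}
The set of $t$ that lie in $T_j$ for infinitely many $i$ has positive measure. Remove from it the local extreme values of $u$, of which there are countably many. For a remaining $t$, consider the spheres $\{u_j=t\}\subset N_i$ along the corresponding subsequence.

Every point of $\{u=t\}$ is a limit of points where $u>t$, and of points where $u<t$. Lemma~\ref{lem:balls} shows that the spheres pass arbitrarily close to it. They therefore converge to $\{u=t\}$. This set is not a point: otherwise one side of the spheres would have size tending to zero, contradicting equicontinuity. Now (T1) provides $\sigma_t$. Transferring the parametrised spheres from $N_i$ to $N$ proves~(1).

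For~(2), choose a countable base of $C(S^2,X)$. For each member $V$, remove the points of $\{t:\sigma_t\in V\}$ that are not two-sided condensation points of this set. Only countably many points are removed in all, and the remaining set $T$ has the required property.
\end{proof}

\begin{lemma}\label{lem:product}
Let $f\in\cF$, $t\in T$ and $\eps>0$. There is $\eta>0$ with the following property. Let $\lambda_0,\lambda_1$ be $\eta$-lifts of $\sigma_t$ whose balls satisfy $K_1\subset\operatorname{int}K_0$, and put $W=K_0\setminus\operatorname{int}K_1$. Then there is a homeomorphism $\Phi\colon S^2\times[0,1]\to W$ with $\Phi(\cdot,j)=\lambda_j$ for $j=0,1$, and
\[
\norm{f(\Phi(\theta,s))-\sigma_t(\theta)}<\eps\quad\text{for all }\theta,s.
\]
\end{lemma}
\begin{proof}
In this proof, ``small'' and ``close'' refer to bounds that tend to zero with $\eta$, independently of the lifts. Since $S^2$ is an absolute neighbourhood retract, $\sigma_t^{-1}$ extends continuously to $\{|u-t|\le\eta_0\}$ for some $\eta_0>0$. Composing with $f$ gives a map $p\colon U\to S^2$, where $U=\{|u\circ f-t|\le\eta_0\}$. On $W$, the maps $f$ and $\sigma_t\circ p$ are close. By Tietze's theorem, a small change of $p$ arranges that $p\circ\lambda_j=\mathrm{id}$.

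The inclusion of $W$ and the map $\lambda_0\circ p$ have close images under $f$. By~(B) and induction over skeleta, they are joined by a homotopy whose tracks have small images. In particular, this homotopy stays in $U$. There is a retraction $U\to W$ that preserves $p$, given by $\lambda_1\circ p$ inside $K_1$ and by $\lambda_0\circ p$ outside $K_0$. So $\mathrm{id}_W$ is homotopic to $\lambda_0\circ p$ \emph{within $W$}, with tracks that are small when measured by $p$.

Write the round sphere $S^3$ as the union of hemispheres $B_0$ and $B_1$, and attach $B_j$ to $W$ by $\lambda_j$. The result $\widehat W$ is a three-sphere, by the annulus theorem. Define $F\colon\widehat W\to S^3$ to be the identity on each $B_j$, and to be $p$, regarded as a map to the equator, on $W$. The preimage of a round ball centred on the equator deforms into its intersection with $W$. It then deforms into a disc of $\lambda_0(S^2)$, within the preimage of a slightly larger ball. Over balls that miss the equator, $F$ is a homeomorphism. Induction over skeleta now gives a homotopy inverse of $F$, with homotopies whose tracks are small in $S^3$.

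By~(T2), $F$ is close to a homeomorphism $H$. Let $B'_j\subset\operatorname{int}B_j$ be slightly smaller concentric balls, chosen in terms of $\eps$. By~(T3), we may assume that $H$ is the identity on each $B_j'$. Then $H^{-1}$ gives a product structure on the union of $W$ with two thin external collars. It is standard on the boundary, and $F$ is almost constant on each fibre. Finally, we push the external collars into internal collars of $\partial W$, chosen so thin that $p$ is almost constant along their fibres. This gives $\Phi$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $t\in T$. The maps $f\in\cF$ that are injective over $\{u=t\}$ form a dense $G_\delta$ subset of $\cF$.
\end{lemma}
\begin{proof}
The condition that all fibres over a given compact set have diameter less than $\eps$ is open. By Baire's theorem, it suffices to show that this condition is dense for the set $\{u=t\}$.

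Let $f\in\cF$ and $\eps_1>0$. By Lemma~\ref{lem:limitspheres}, $\sigma_t$ has arbitrarily fine lifts lying in $\{u\circ f<t\}$, and also in $\{u\circ f>t\}$. Choose a lift $\lambda_0$ of the first kind, fine enough for Lemma~\ref{lem:product} with error $\eps_1$. Next choose $\eps_2<\eps_1$ such that $\lambda_0\circ\sigma_t^{-1}$ takes sets of diameter at most $2\eps_2$ to sets of diameter less than $\eps/2$. Choose much finer lifts $\lambda_1$ and $\lambda_2$, of the first and second kinds respectively, so that the three balls are nested and the region between $\lambda_1$ and $\lambda_2$ contains $\{u\circ f=t\}$.

Lemma~\ref{lem:product} gives an embedding $\Phi\colon S^2\times[0,2]\to N$ with $\Phi(\cdot,j)=\lambda_j$. Its error is less than $\eps_1$ everywhere, and less than $\eps_2$ on $S^2\times[1,2]$. Extend it to $S^2\times[0,3]$ by a thin collar. Each fibre of $f$ over $\{u=t\}$ lies in a set $\Phi(D\times[1,2])$ with $\operatorname{diam}\lambda_0(D)<\eps/2$.

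Let $h$ be the homeomorphism of $N$ induced by a reparametrisation of $[0,3]$ that moves $[1,2]$ very close to $0$. Then the fibres of $f\circ h^{-1}$ over $\{u=t\}$ have diameter less than $\eps$, and $\norm{f\circ h^{-1}-f}_\infty\le2\eps_1$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm}(1)]
For each of our countably many limit functions $u$, choose a level $t\in T$ and two approximating sequences as in Lemma~\ref{lem:limitspheres}(2). By Lemma~\ref{lem:generic}, the maps that are injective over all of these spheres are dense in $\cF$. Let $f$ be such a map.

By compactness, the embeddings $f^{-1}\circ\sigma_{t_k}$ converge uniformly to $f^{-1}\circ\sigma_t$, and they do so from both sides. The set $K=\{u\circ f\ge t\}$ lies in the interior of a three-ball, by~(B). Hence $K$ is itself a three-ball, by~(T4). It is a union of fibres, and the fibres that meet $\partial K$ are points.

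We claim that a homeomorphism of $K$, fixed on $\partial K$, makes all fibres in $K$ as small as we please. Identify $K$ with the Euclidean unit ball. Given $k$, compactness provides radii $\frac12<r_1<\dots<r_k<1$ with two properties: fibres that meet $\{|y|\ge r_1\}$ have diameter less than $1/k$, and no fibre meets both $\{|y|\le r_l\}$ and $\{|y|\ge r_{l+1}\}$. A radial homeomorphism that sends $r_l$ to $l/(k+1)$ then makes the diameter of every fibre $O(1/k)$. This proves the claim.

Now fix $\eps>0$ and a small scale $r$. The balls $K$ at this scale cover $N$, and fall into $n$ families of disjoint balls. We apply the claim to each family in turn, replacing $f$ each time by its composition with the inverse of the resulting homeomorphism. Each step changes $f$ by at most $r$. It makes all fibres in the balls of that family smaller than $\eps$, and leaves the other fibres unchanged. We obtain an element of $\cF$, within $nr$ of $f$, all of whose fibres have diameter less than $\eps$.

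Such maps therefore form a dense open subset of $\cF$ for every $\eps$. By Baire's theorem, $\cF$ contains an injective map $f$, which is a homeomorphism $N\to X$. If $f_i\circ h_i\to f$, then the maps $h_i\circ f^{-1}\colon X\to N_i$ are the required homeomorphisms.
\end{proof}

\subsection{The summands that can be lost}
We use the warped $\mu$-bubbles of Gromov, in the form given by Chodosh and Li~\cite{CL}.

\begin{proof}[Proof of Theorem~\ref{thm}(2)]
Suppose that the assertion fails for arbitrarily large $i$. By geometrisation, some $P_{y,i}$ then contains a punctured copy of a closed aspherical manifold $Z$. Choose $x\in P_{y,i}$ and a small fixed $\rho$, and let $u=\zeta(\hat b_x/\rho)$ be as in Corollary~\ref{cor:cutoff}. For large $i$, we have $u=1$ on $P_{y,i}$. Moreover, $\norm{\nabla u}_3\le C$, and the support of $u$ has volume at most $C\rho^3$. Put $h=\sqrt{\Lambda+1}\,(1-u)$. Then
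\[
s_g+h^2-2|\nabla h|\ge1-V,\qquad\text{where }\norm{V}_{3/2}\le C\rho.
\]
We may take $V$ to be smooth. If $\rho$ is small, the Sobolev inequality shows that $-2\Delta+1-V$ is a positive operator. Its first eigenfunction $w>0$ therefore satisfies
\begin{equation}\label{bubble}
s_g+h^2-2|\nabla h|-2w^{-1}\Delta w>0.
\end{equation}

The manifold $Z$ has a finite cover with positive first Betti number~\cite{Ag,AFW}, and this has a two-ended infinite cyclic cover $\widetilde Z$. Let $\widetilde M$ be the cover of $M_i$ induced by the collapsing map $M_i\to Z$. Choose a domain $\Omega_0\subset\widetilde M$ that contains one end and omits the other, and whose compact boundary lies over the interior of the punctured copy of $Z$. We minimise
\[
\int_{\partial\Omega}w+\int_{\Omega\triangle\Omega_0}hw
\]
over sets $\Omega$ of locally finite perimeter. This is the warped $\mu$-bubble functional for the smooth function that equals $h$ on $\Omega_0$ and $-h$ elsewhere. It is non-negative, so a minimiser exists by local compactness and lower semicontinuity. Its boundary $\Sigma$ is smooth, with finite area and bounded mean curvature. Since $\widetilde M$ has bounded geometry, $\Sigma$ is compact. The integral of $hw$ over each end is infinite, so $\Sigma$ is homologous to $\partial\Omega_0$.

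The second variation formula of~\cite{CL}, with normal speed $w^{-1/2}$, shows that on each component $\Sigma'$ the integral of the left-hand side of~\eqref{bubble} is at most $4\pi\chi(\Sigma')$. So $\Sigma$ consists of spheres, and its image in the aspherical manifold $\widetilde Z$ is null-homologous. But $\partial\Omega_0$ separates the ends of $\widetilde Z$, a contradiction.
\end{proof}

\section{A remark on mass and regularity}

A form of the positive mass theorem survives on our limit spaces. Suppose that the $M_i$ are asymptotically flat and that $\norm{(s_{g_i})_-}_{3/2}\to0$, as for the approximating metrics of~\cite{GT}. Testing~\eqref{ODE} against $\frac12e^{-|t-t_0|}$ gives $a\le4\pi+o(1)$, which is the estimate of~\cite{MW} up to a vanishing error. Hence
\[
\int_{B(x,r)}|\nabla b_x|^3\le(1+o(1))\tfrac{4\pi}3r^3,\qquad\text{while}\qquad\int_{B(x,r)}|\nabla b_x|^2=\tfrac{4\pi}3r^3.
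\]
By H\"older's inequality, $\mu(B(x,r))\ge\frac{4\pi}3r^3$ for every ball in $X$. On a smooth manifold $B(x,r)$ has capacity $r$, so this expresses the non-negativity of the capacity--volume deficit by which Jauregui~\cite{Jau} defines mass.

Our homeomorphisms come from Baire's theorem, and we obtain no modulus of continuity for them. For Ricci limit spaces, the charts of~\cite{ST} are bi-H\"older. We do not know whether the same is true here. We have also not treated non-separating spheres. A thin handle can join two distant regions without lowering the scalar curvature by much, so~\eqref{quasi} should not be expected in their presence.

\end{document}
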